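\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\def\CD{{\cal D}}
\def\CM{{\cal M}}
\def\CS{{\cal S}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newenvironment{remark}{\par\smallskip\noindent\textbf{Remark.}\ }{\par\smallskip}
\newenvironment{Def}{\par\smallskip\noindent\textbf{Definition.}\ }{\par\smallskip}
\newenvironment{proof}[1][{}]{\par\smallskip\noindent\textit{Proof #1: }\ }{\hfill$\Box$\par\smallskip}

\begin{document}
\begin{center}
{\Large\bf Murphy operators and the irreducibility\\[4pt] of quantum representations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 1cm

\begin{abstract}
The $SU(N)$ quantum theory at level $k$ gives a projective representation of the mapping class group of each surface with labelled points. I prove that this representation, when non-zero, is irreducible for all $N$, all $k$ and every genus $g\ge2$, provided that one point carries the fundamental label. The other labels are arbitrary. The surface group which moves that one point already acts irreducibly, and different choices of the other labels give inequivalent representations of it.

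Moving the point round a simple closed curve gives a Murphy operator. By Morton's formula for the power sums in the skein of the annulus, this operator records how the curve operators change when the curve crosses the point. A straightening argument for tangles recovers the curve operators from these changes.
\end{abstract}

\section*{Introduction.}

The Witten-Reshetikhin-Turaev theory for $SU(N)$ at level $k$ assigns a finite-dimensional Hilbert space to each closed oriented surface with labelled points. The pure mapping class group acts projectively on this space, and it is a long-standing problem to decide when the action is irreducible.

For $SU(2)$ a good deal is known. Roberts \cite{Roberts} proved irreducibility for closed surfaces when $k+2$ is prime, and Kuperberg and Ming \cite{KM} treated surfaces with boundary in the prime case. Koberda and Santharoubane \cite{KS2} proved irreducibility at {\em every} level, as long as one point carries the fundamental label. Their proof recovers the curve operators with the help of the mapping classes which push that point round a loop. They had earlier used point-pushing to construct new representations of surface groups \cite{KS1}.

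Some condition on the labels is needed. Andersen and Fjelstad \cite{AF} constructed operators which split many of the representations for closed surfaces, and for $N\ge3$ charge conjugation is one such operator.

The best known positive results for $N\ge3$ are in genus zero, with all labels but one fundamental. These are Wenzl's representations of the Hecke algebras \cite{Wenzl}, whose closed images were found by Freedman, Larsen and Wang \cite{FLW}. As far as I know, the analogue of the theorem of Koberda and Santharoubane has remained open for every $N\ge3$. There are two obstacles. A Dehn twist or a push round a simple curve has far fewer eigenvalues than there are labels, so it cannot tell the labels apart. Moreover the space of a pair of pants can have large dimension, and Dehn twists act on it by scalars.

In this paper I prove that analogue for all $N$ and $k$ in genus $g\ge2$, and in genus one under a condition on the labels. The result is stronger than the statement for the mapping class group, since only the surface group is used. I also show by an example that the statement fails in genus zero. The case in which no label is fundamental is not treated.

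The main idea comes from Morton's work on the Murphy operators \cite{Morton}. He represents their power sums by encircling a bundle of strings with elements $P_m$ of the skein of the annulus. His proof rests on the relation
\[[P_m,e]=(s^m-s^{-m})a^m,\]
where $e$ is a string which crosses the annulus and $a$ is a string which also winds once round it. The left side involves a whole label, while the right side involves only the Murphy operator $a$. On a surface, $a$ belongs to the surface group. So although this group does not visibly contain any curve operator, it does contain the change in each $P_m$ as a curve is moved across the point.

Section 1 recalls the theory, and section 2 states the results. In section 3 I use Morton's relation to prove the main theorem, assuming two facts about tangles in a thickened surface. These are proved in section 4, along with a non-vanishing result.

\section{The skein model of the $SU(N)$ theory.}

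Fix $N\ge2$ and $k\ge1$, and set
\[\ell=N+k,\qquad s=e^{\pi i/\ell},\qquad x=e^{-\pi i/N\ell}.\]
Framed oriented tangles are taken modulo the Homfly relation
\begin{equation}\label{skein}
x^{-1}L_+-xL_-=(s-s^{-1})L_0,
\end{equation}
with a positive curl counting as the scalar $\theta=xs^N$.

Write $\CM$ for the modular category of $SU(N)$ at level $k$. It is unitary \cite{Wenzl2}, and has the following description \cite{Blanchet}. Every simple object is a summand of a tensor power of the fundamental object $X$, which is drawn as a single string. The morphisms between tensor products of copies of $X$ and $X^*$ are spanned by tangles with $N$-valent sources and sinks. A source lying next to a sink can be replaced by a linear combination of $N$-string braids.

\subsection{Labels and their variables.}

The simple objects of $\CM$ are called {\em labels}. They are indexed by integer sequences $\lambda=(\lambda_1\ge\cdots\ge\lambda_N)$ with $\lambda_1-\lambda_N\le k$, modulo the addition of a constant sequence. The trivial label is $0$, and $X=(1,0,\ldots,0)$. The {\em class} of $\lambda$ is $|\lambda|=\sum\lambda_i$ modulo $N$. Classes add under tensor product.

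The object $\lambda\otimes X$ is the sum, without multiplicities, of those labels $\lambda'$ which arise by increasing one entry of $\lambda$ by $1$. Write $\lambda\to\lambda'$ in this case.

\begin{lemma}\label{Chain}
Any two labels $\lambda,\nu$ of the same class are joined by a chain
\[\lambda\to\kappa^1\leftarrow\lambda^1\to\kappa^2\leftarrow\cdots\to\kappa^m\leftarrow\nu .\]
\end{lemma}
\begin{proof}
The label $\nu$ is a summand of $\lambda\otimes\eta$ for some label $\eta$ of class $0$. Now $\eta$ is a summand of $X^{\otimes m}$ for some multiple $m$ of $N$, and $0$ is a summand of $(X^*)^{\otimes m}$. Hence $\nu$ is a summand of $\lambda\otimes(X\otimes X^*)^{\otimes m}$. Tensoring with one factor at a time gives the chain.
\end{proof}

To each label attach the numbers
\[\xi_i(\lambda)=x^{2|\lambda|}s^{2\lambda_i+N+1-2i},\qquad i=1,\ldots,N.\]
They are the eigenvalues of $\exp(2\pi i(\lambda+\rho)/\ell)\in SU(N)$, where $\rho$ is half the sum of the positive roots. Since $(\lambda+\rho)/\ell$ lies in the interior of the fundamental alcove, they are distinct, and their set $\Xi(\lambda)$ determines $\lambda$. Note that
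\begin{equation}\label{class}
\xi_i(\lambda)^\ell=(-1)^{N+1}e^{-2\pi i|\lambda|/N},
\end{equation}
so any one of them determines the class of $\lambda$.

The twist on $\lambda$ is the scalar $\theta_\lambda=s^{(\lambda,\lambda+2\rho)}$. If $\lambda'$ comes from $\lambda$ by increasing the $i$th entry then
\begin{equation}\label{step}
\frac{\theta_{\lambda'}}{\theta_\lambda}=sx\,\xi_i(\lambda),\qquad
\xi_i(\lambda')=x^2s^2\xi_i(\lambda),\qquad
\xi_j(\lambda')=x^2\xi_j(\lambda)\quad(j\ne i).
\end{equation}

\subsection{Surfaces and sectors.}

I use the following standard properties of the quantum theory built from $\CM$; see \cite{Turaev,BK}. A framed point with a label is treated in the same way as a boundary circle with that label.

\begin{enumerate}
\item[(a)] A closed surface of genus $h$ with labels $\nu_1,\ldots,\nu_t$ has the space
\[\Hom(0,H^{\otimes h}\otimes\nu_1\otimes\cdots\otimes\nu_t),\qquad H=\bigoplus_\lambda\lambda\otimes\lambda^*.\]

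\item[(b)] An oriented simple closed curve $\gamma$ which avoids the labelled points splits the space into orthogonal {\em sectors}, one for each label $\lambda$. The sector $\lambda$ is the space of the surface cut along $\gamma$, with labels $\lambda$ and $\lambda^*$ on the new boundary circles. Write $E_\lambda(\gamma)$ for the projection to it. The projections for disjoint curves commute.

\item[(c)] A ribbon graph in the product of the surface with an interval $I$, with ends at the labelled points, gives an operator on the space. These operators respect the relations of $\CM$, and braids give unitary operators. A graph which misses $\gamma\times I$ preserves the sectors of $\gamma$. The curve $\gamma$ itself, suitably oriented and decorated by a symmetric function $f$, acts on the sector $\lambda$ as the scalar $f(\Xi(\lambda))$.

\item[(d)] The space of the boundary of a handlebody is spanned by the vectors of ribbon graphs in the handlebody.
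\end{enumerate}

Write $\langle\gamma\rangle$ for the operator given by a single string along the oriented curve $\gamma$. By (c) it is a linear combination of the projections $E_\lambda(\gamma)$.

\section{The representations of the surface group.}

Let $\Sigma$ be a closed connected oriented surface of genus $g\ge1$, with framed points $p_0,p_1,\ldots,p_r$. Give $p_0$ the label $X$, and give the other points labels $\mu=(\mu_1,\ldots,\mu_r)$. Write $V_g(\mu)$ for the resulting space.

Let $G$ be the group of framed loops at $p_0$ in $\Sigma\setminus\{p_1,\ldots,p_r\}$, that is, the fundamental group of the unit tangent bundle of this surface. An element of $G$ defines a braid in $\Sigma\times I$, in which $p_0$ follows the loop and the other points stay still. This gives a unitary representation of $G$ on $V_g(\mu)$.

A change of framing acts by a power of $\theta$. So we also have a projective representation of $\pi_1(\Sigma\setminus\{p_1,\ldots,p_r\},p_0)$. It is the restriction of the representation of the pure mapping class group to the point-pushing subgroup.

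\begin{Def}
The list $\mu$ is {\em admissible} if $V_{g-1}(\mu)\ne0$.
\end{Def}

\begin{theorem}\label{Main}
Let $g\ge1$. The spaces $V_g(\mu)$, for admissible $\mu$, are irreducible and pairwise inequivalent representations of $G$.
\end{theorem}

For $g\ge2$ the condition excludes only the zero spaces.

\begin{theorem}\label{Nonzero}
Let $h\ge1$. Then $V_h(\mu)\ne0$ if and only if $1+\sum|\mu_i|\equiv0\bmod N$.
\end{theorem}

Theorem \ref{Main} is proved in section \ref{Power}, and theorem \ref{Nonzero} in section \ref{Tangles}. Together they give the following result.

\begin{corollary}\label{MCG}
For all $N\ge2$, $k\ge1$ and $g\ge2$, and any labels $\mu$ with $V_g(\mu)\ne0$, the pure mapping class group acts irreducibly on $V_g(\mu)$. So does its point-pushing subgroup at $p_0$.
\end{corollary}

The same holds for the Galois conjugates of these representations, since irreducibility over ${\bf C}$ is preserved by automorphisms of ${\bf C}$. By the theorem of Andersen and Ueno \cite{AU} it also holds for the monodromy of $sl(N)$ conformal blocks. In that language, the monodromy is already irreducible when the Riemann surface is fixed and only $p_0$ moves.

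The surface group accounts for almost all of the closed image of the mapping class group.

\begin{corollary}
Let $\mu$ be admissible. In $PU(V_g(\mu))$, the closure of the image of $G$ has finite index in the closure of the image of the pure mapping class group.
\end{corollary}
\begin{proof}
Call the closures $K_1\subset K_2$. The point-pushing subgroup is normal, so $K_1$ acts trivially on ${\rm Lie}\,K_2/{\rm Lie}\,K_1$. Since $K_1$ is compact, ${\rm Lie}\,K_1$ has a complement in ${\rm Lie}\,K_2$ on which $K_1$ acts trivially. This complement consists of traceless operators which commute with $G$, so it is zero by theorem \ref{Main}.
\end{proof}

We also get representations of closed surface groups.

\begin{corollary}
Suppose that $N$ and $k$ are coprime and $g\ge2$. Choose $0<d<N$ with $dk\equiv-1\bmod N$, and let $J$ be the label with $d$ entries $k$ and the rest $0$. Then $V_g(J)$ is an irreducible projective unitary representation of $\pi_1(\Sigma,p_0)$, whose equivalence class is fixed by the mapping class group.
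\end{corollary}
\begin{proof}
The label $J$ is invertible, so $X\otimes J$ is simple and the loop round $p_1$ acts as a scalar. The projective representation therefore factors through $\pi_1(\Sigma,p_0)$, and corollary \ref{MCG} applies. Every mapping class has a representative which fixes $p_0$ and $p_1$, and the operator of this representative gives the equivalence.
\end{proof}

\begin{remark}
Corollary \ref{MCG} is false in genus zero. Take $N=4$ and $k$ large, so that the fusion rules needed here are the Littlewood-Richardson rules. Set $\alpha=(2,2,1,0)$ and $\nu=(5,3,2,1)$. The space $\Hom(\nu,X\otimes\alpha\otimes\alpha)$ has dimension $c_{\alpha\alpha}^{(4,3,2,1)}=2$. To reach $\nu_1=5$, the object $X$ must fuse with either copy of $\alpha$ to give $(3,2,1,0)$. The loops round the two copies of $\alpha$ therefore act as scalars, and they generate the pure mapping class group of the sphere with four points.

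I have not decided the case of genus one when $\mu$ is not admissible.
\end{remark}

\section{Power sums and the Murphy operator.}\label{Power}

Write $V$ for the sum of the spaces $V_g(\mu)$ over all admissible $\mu$, and $1_\mu$ for the projection to the summand $V_g(\mu)$. Since $G$ acts unitarily, theorem \ref{Main} says that the operators on $V$ which commute with $G$ are the linear combinations of the $1_\mu$.

Let $\gamma_-$ be any non-separating simple closed curve which avoids the labelled points. Push a copy of it across $p_0$, along an embedded arc, to get a curve $\gamma_+$. The two curves bound an annulus $A$ which contains $p_0$ and no other labelled point. Write $G_\pm\subset G$ for the subgroup of loops which miss $\gamma_\pm$. By (c), $G_\pm$ preserves the sectors of $\gamma_\pm$.

Orient the curves in parallel, in such a way that the space
\[V_{\lambda\lambda'}=E_\lambda(\gamma_-)E_{\lambda'}(\gamma_+)V\]
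vanishes unless $\lambda\to\lambda'$.

\begin{Def}
The {\em Murphy operator} $a$ of $A$ is the operator of the loop which takes $p_0$ once round $A$. Its direction and framing are chosen so that it is the quotient of the Dehn twists in $\gamma_+$ and $\gamma_-$, acting on $V_{\lambda\lambda'}$ as $\theta_{\lambda'}/\theta_\lambda$.
\end{Def}

This loop lies in both $G_+$ and $G_-$. For a curve $\gamma$, write $P_m(\gamma)$ for the operator which acts on the sector $\lambda$ as $\sum_i\xi_i(\lambda)^m$. By (c) it is the curve $\gamma$ decorated by the $m$th power sum. Morton's relation \cite{Morton} takes the following form.

\begin{theorem}\label{Morton} {\rm (Morton)}. For every $m\ge1$ we have
\[x^{-m}P_m(\gamma_+)-x^mP_m(\gamma_-)=(s^m-s^{-m})a^m.\]
\end{theorem}
\begin{proof}
In this setting it can be read off from (\ref{step}). On $V_{\lambda\lambda'}$ the terms with $j\ne i$ cancel, leaving
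\[x^m(s^{2m}-1)\xi_i(\lambda)^m=(s^m-s^{-m})\bigl(sx\,\xi_i(\lambda)\bigr)^m.\]
\end{proof}

For a complex number $y\ne0$, let $Q_y(\gamma)$ be the sum of the projections $E_\lambda(\gamma)$ with $y\in\Xi(\lambda)$. Then
\begin{equation}\label{Q}
P_m(\gamma)=\sum_y y^mQ_y(\gamma),\qquad E_\lambda(\gamma)=\prod_{y\in\Xi(\lambda)}Q_y(\gamma).
\end{equation}

\begin{corollary}\label{Jump}
The difference $Q_{x^2y}(\gamma_+)-Q_y(\gamma_-)$ is a polynomial in $a$.
\end{corollary}
\begin{proof}
Write $[a=u]$ for the projection to the eigenspace of $a$ with eigenvalue $u$. Both sides of theorem \ref{Morton} are finite combinations of geometric sequences in $m$. Comparing the coefficients of $(xy)^m$ gives
\[Q_{x^2y}(\gamma_+)-Q_y(\gamma_-)=[a=s^{-1}xy]-[a=sxy].\]
\end{proof}

\subsection{Recovering the sectors.}

To pass from the differences to the projections themselves I need to know that an invariant subspace cannot be confined to a few sectors.

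\begin{theorem}\label{Spread}
Let $W$ be a subspace of $V$.
\begin{enumerate}
\item[{\rm(i)}] Suppose that $W$ is invariant under $G_+$ and $G_-$. If $E_\lambda(\gamma_-)W\ne0$, then $E_\nu(\gamma_-)W\ne0$ for every $\nu$ in the class of $\lambda$.
\item[{\rm(ii)}] If $W$ is non-zero and invariant under $G$, then $E_\nu(\gamma_-)W\ne0$ for every label $\nu$.
\end{enumerate}
\end{theorem}
The proof is in section \ref{Tangles}. The next theorem is the central step.

\begin{theorem}\label{Sectors}
An operator $B$ on $V$ which commutes with $G$ also commutes with $E_\lambda(\gamma)$, for every label $\lambda$ and every non-separating simple closed curve $\gamma$ which avoids the labelled points.
\end{theorem}
\begin{proof}
Take $\gamma_-=\gamma$. Fix $y$, and set
\[Q=Q_y(\gamma_-),\qquad Q'=Q_{x^2y}(\gamma_+),\qquad R=QB(1-Q).\]
Since $Q$ is idempotent,
\begin{equation}\label{R}
2R=[Q,B]+[Q,[Q,B]].
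\end{equation}
Both $B$ and $Q$ commute with $a$, and hence so does $[Q,B]$. By corollary \ref{Jump} we can therefore replace $Q$ by $Q'$ throughout the right side of (\ref{R}). This gives a second expression
\[R=Q'B(1-Q').\]
The first expression shows that $R$ commutes with $G_-$, and the second that it commutes with $G_+$. Its image $W$ is thus invariant under both groups.

Suppose that $R\ne0$. By (\ref{class}), the labels $\lambda$ with $y\in\Xi(\lambda)$ all have the same class $c$. Since $0\ne W\subset QV$, theorem \ref{Spread}(i) shows that {\em every} label $\nu$ of class $c$ has $y\in\Xi(\nu)$. So $Q$ is the projection to the sum of all the sectors of class $c$.

By (\ref{class}) and (\ref{step}) this sum is an eigenspace of $a^\ell$. Then $Q$ is a polynomial in $a$, so it commutes with $B$, and $R=0$. This is a contradiction.

Hence $QB(1-Q)=0$. The adjoint of $B$ also commutes with $G$, so $(1-Q)BQ=0$ as well. Thus $B$ commutes with every $Q_y(\gamma)$, and by (\ref{Q}) with every $E_\lambda(\gamma)$.
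\end{proof}

\subsection{The trivial sector.}

Write $E_0=E_0(\gamma_-)$. By (b),
\[E_0V\cong\bigoplus_\mu V_{g-1}(\mu),\]
and every summand is non-zero because $\mu$ is admissible. On this sector the simple closed curves of $\Sigma$ are enough to produce all operators.

\begin{theorem}\label{Tube}
The operators $E_0\langle\delta'\rangle\langle\delta\rangle E_0$, where $\delta$ and $\delta'$ are non-separating simple closed curves avoiding the labelled points, generate the unital algebra $\bigoplus_\mu\End\,V_{g-1}(\mu)$.
\end{theorem}
This is also proved in section \ref{Tangles}. It disposes of the multiplicity spaces of pairs of pants without any calculation in them.

\begin{proof}[of theorem \ref{Main}]
Let $B$ commute with $G$. By theorem \ref{Sectors} it commutes with $E_0$, and with $\langle\delta\rangle$ for every non-separating $\delta$. By theorem \ref{Tube} its restriction to $E_0V$ therefore acts on each summand $V_{g-1}(\mu)$ as a scalar $c_\mu$.

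Set $B'=B-\sum c_\mu1_\mu$. This commutes with $G$, and $E_0B'=B'E_0=0$. The image of $B'$ is then invariant under $G$ and killed by $E_0$. It is zero by theorem \ref{Spread}(ii), and so $B=\sum c_\mu1_\mu$.
\end{proof}

\section{Tangles in a thickened surface.}\label{Tangles}

It remains to prove theorems \ref{Spread}, \ref{Tube} and \ref{Nonzero}. The first two start from a standard fact, whose proof I include. A {\em link} means a framed oriented link with all its strings labelled by $X$.

\begin{lemma}\label{Links}
Let $F$ be a compact connected oriented surface with non-empty boundary, and write $V(F;\nu)$ for its space with boundary labels $\nu$. The operators of links in $F\times I$ span $\bigoplus_\nu\End\,V(F;\nu)$.
\end{lemma}
\begin{proof}
The manifold $F\times I$ is a handlebody, bounded by the double of $F$. By (b) the space of the double is $\bigoplus_\nu V(F;\nu)\otimes V(F;\nu)^*$. Under this identification the vector of a ribbon graph is its family of operators, up to non-zero factors which depend only on $\nu$. So ribbon graphs span, by (d).

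The description of $\CM$ in section 1 turns a ribbon graph into a linear combination of graphs with strings labelled $X$, whose only vertices are $N$-valent sources and sinks. Each graph is closed, so it has as many sources as sinks. Since $F\times I$ is connected, each source can be moved next to a sink, and the pair can then be replaced by braids.
\end{proof}

\subsection{Straightening the open string.}

Let $F$ be the connected surface obtained from $\Sigma$ by removing the interior of $A$ and small discs round $p_1,\ldots,p_r$. Write $\CS$ for the span of the operators on $V$ given by links in $F\times I$, with all the labelled points held still.

Call the spaces $1_\mu E_\lambda(\gamma_\pm)V$ the {\em blocks} of $\gamma_\pm$, and write $\CD_\pm$ for the algebra of all operators which preserve each of these blocks. A link in $F\times I$ can be kept away from both curves, so $\CS\subset\CD_+\cap\CD_-$.

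The next argument is the one which Morton applies to the annulus with one open string in \cite{Morton}.

\begin{lemma}\label{Straight}
The algebra $\CD_\pm$ is spanned by the products $Sw$ with $S\in\CS$ and $w\in G_\pm$.
\end{lemma}
\begin{proof}
The two cases are alike, so consider $\CD_-$. Cutting along $\gamma_-$ leaves $F$, with $A$ attached to it as a collar along $\gamma_+$. Apply lemma \ref{Links} to this surface with a disc round $p_0$ removed. It shows that $\CD_-$ is spanned by tangles in $(F\cup A)\times I$ which consist of a link and the vertical string at $p_0$.

Over the middle part of $I$, squeeze the collar into $F$ by an isotopy. The tangle is now given by a diagram on $F$ made of closed curves and one arc. The ends of the arc lie side by side on $\gamma_+$, and are joined directly across $A$ to the bottom and top copies of $p_0$.

I show by induction on the number of crossings that every diagram of this kind gives an operator of the required form. Smoothing a crossing gives a diagram of the same kind with fewer crossings, so by (\ref{skein}) we are free to switch crossings. Switch them so that the arc passes under every closed curve, and meets each of its own crossings first as the undercrossing.

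The arc can now be made to rise steadily through the lower half of $I$ and return to $p_0$. It then continues vertically, while the closed curves lie in the upper half of $F\times I$. The lower half gives an element $w\in G_-$, up to a power of $\theta$, and the upper half gives an element $S\in\CS$.
\end{proof}

\begin{proof}[of theorem \ref{Spread}]
Let $W$ be invariant under $G_+$ and $G_-$. Lemma \ref{Straight} gives
\[\CD_-W=\CS W=\CD_+W.\]
Call this space $U$. The algebra $\CD_\pm$ is the product of the full matrix algebras of the blocks of $\gamma_\pm$. So $U$ is the sum of the blocks of $\gamma_-$ to which $W$ has non-zero projection, and it is also the sum of the blocks of $\gamma_+$ to which $W$ has non-zero projection. In particular each block of either curve lies in $U$ or is orthogonal to it.

Let $\mu$ be admissible and $\lambda\to\lambda'$. I claim that $1_\mu V_{\lambda\lambda'}\ne0$. By (b) this space is the tensor product of the spaces of $A$ and $F$. The first factor is $1$-dimensional. The second is the space of a surface of genus $g-1$ with labels $\lambda^*,\lambda'$ and $\mu$. Since $X$ is a summand of $\lambda^*\otimes\lambda'$, it contains $V_{g-1}(\mu)$, which is non-zero.

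The blocks $1_\mu E_\lambda(\gamma_-)V$ and $1_\mu E_{\lambda'}(\gamma_+)V$ thus have non-zero intersection, so one lies in $U$ if and only if the other does. Hence
\begin{equation}\label{Edge}
E_\lambda(\gamma_-)W\ne0\iff E_{\lambda'}(\gamma_+)W\ne0\qquad\mbox{whenever }\lambda\to\lambda'.
\end{equation}
Part (i) now follows from lemma \ref{Chain}.

For part (ii) choose a simple loop $b$ at $p_0$ which leaves $A$ through $\gamma_-$, crosses $F$, and returns through $\gamma_+$. Pushing $p_0$ along $b$ carries $\gamma_+$ to $\gamma_-$, up to isotopy. The operator of $b$ therefore conjugates $E_{\lambda'}(\gamma_+)$ to $E_{\lambda'}(\gamma_-)$.

If $W$ is invariant under $G$ we can then replace $\gamma_+$ by $\gamma_-$ in (\ref{Edge}). So when $W\ne0$ it has non-zero projection to a sector of every class, and part (i) completes the proof.
\end{proof}

\subsection{Knots from two simple curves.}

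Regard $\Sigma$ as a surface $\Sigma'$ of genus $g-1$ with a tube added. The tube has meridian $\gamma_-$, and its feet are at points $q_1,q_2$ of $\Sigma'$. Write $\Sigma''$ for $\Sigma'$ with all the labelled points removed, including $p_0$.

A simple arc $u$ between $q_1$ and $q_2$ in $\Sigma''$ closes up along the tube to a simple closed curve $\hat u$ in $\Sigma$. This curve meets $\gamma_-$ once, so it is non-separating.

Given simple arcs $u$ from $q_2$ to $q_1$ and $u'$ from $q_1$ to $q_2$, form a knot $K(u,u')$ in $\Sigma''\times I$ by placing $u'$ at a higher level than $u$ and joining their ends vertically.

\begin{lemma}\label{Bridge}
The operator $E_0\langle\hat u'\rangle\langle\hat u\rangle E_0$ is a non-zero multiple of the operator of $K(u,u')$ on $\bigoplus_\mu V_{g-1}(\mu)$.
\end{lemma}
\begin{proof}
The inclusion of the trivial sector is, up to a constant, the map of the cobordism from $\Sigma'$ to $\Sigma$ which attaches a $1$-handle. The projection to this sector comes from the reverse cobordism. The operator in question is therefore given by the composite of these two cobordisms, with $\hat u$ and $\hat u'$ at two levels in the middle.

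The curve $\gamma_-$ bounds a disc in each half. These discs form a sphere which meets the link in two points of opposite sign. The space of such a sphere is $1$-dimensional. So, at the cost of a non-zero constant, we can cut along the sphere and fill in both copies by balls containing a trivial arc. The result is $\Sigma'\times I$ with the knot $K(u,u')$. The constant, and any power of $\theta$ from the framing, are independent of $\mu$.
\end{proof}

\begin{proof}[of theorem \ref{Tube}]
The given operators preserve each $V_{g-1}(\mu)$. By lemma \ref{Links} it is enough to show that they generate the operators of all links in $\Sigma''\times I$.

Call a knot {\em ascending} if it rises steadily from a base point until it is directly above that point, and then drops back vertically. The crossings of any diagram can be switched to give ascending knots stacked one above another. By (\ref{skein}) and induction on the number of crossings, the ascending knots generate the algebra of link operators. By lemma \ref{Bridge} it remains to show that an ascending knot is isotopic to some $K(u,u')$, apart from its framing.

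After an isotopy, an ascending knot consists of four pieces. There is a fixed short arc $u_0$ from $q_2$ to $q_1$ at the bottom, a rising string from $q_1$ to $q_1$, the reverse of $u_0$ at the top, and a vertical string at $q_2$. Choose an isotopy $h_t$ of $\Sigma''$, starting at the identity and fixing $q_2$, such that the rising string is the set of points $(h_t(q_1),t)$.

The map $(z,t)\mapsto(h_1h_t^{-1}(z),t)$ is isotopic to the identity of $\Sigma''\times I$. It makes the rising string vertical, fixes the top arc and the string at $q_2$, and takes the bottom arc to the simple arc $h_1(u_0)$. The image of the knot is thus of the form $K(u,u')$.
\end{proof}

\subsection{Non-vanishing in positive genus.}

For $\nu\in{\bf Z}^N$ write $t(\nu)\in SU(N)$ for the diagonal matrix with entries
\[\exp\bigl(2\pi i(\nu_j-|\nu|/N)/k\bigr).\]
The alcove is a fundamental domain for the affine Weyl group, so each $t(\nu)$ is conjugate to $t(\lambda)$ for some label $\lambda$. In that case $t(\nu)^{-1}$ is conjugate to $t(\lambda^*)$.

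I use Belkale's saturation theorem for fusion coefficients \cite{Belkale}, in its form as a solution of the multiplicative eigenvalue problem (see also \cite{AW}). {\em Three labels whose classes sum to zero have $0$ as a summand of their tensor product if and only if there are conjugates of their three matrices $t(\cdot)$ with product $1$.}

\begin{proof}[of theorem \ref{Nonzero}]
The condition is necessary by (a), since every summand of $H$ has class $0$.

Suppose that it holds, and choose a simple summand $\eta$ of $X\otimes\mu_1\otimes\cdots\otimes\mu_r$. This has class $0$, so it can be represented by a sequence with $|\eta|=0$. Set $\nu_j=\eta_1+\cdots+\eta_j$ and $\tilde\nu=(\nu_N,\nu_1,\ldots,\nu_{N-1})$. Since $\nu_N=0$ we have $\eta=\nu-\tilde\nu$, and so
\[t(\tilde\nu)\,t(\nu)^{-1}\,t(\eta)=1.\]
The matrices $t(\nu)$ and $t(\tilde\nu)$ are conjugate to the same $t(\lambda)$. By Belkale's theorem $0$ is a summand of $\lambda\otimes\lambda^*\otimes\eta$, and hence of $H\otimes\eta$. Since $H$ also contains $0$, it follows from (a) that $V_h(\mu)\ne0$ for every $h\ge1$.
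\end{proof}

\end{document}
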